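\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Oo}{\mathscr{O}}
\newcommand{\Ee}{\mathscr{E}}
\newcommand{\Ff}{\mathscr{F}}
\newcommand{\Gg}{\mathscr{G}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\fpt}{fpt}
\renewcommand{\epsilon}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary*}{Corollary}
\newtheorem{obs}{Observation}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title{Lattice $n$-polytopes with edges longer than $3n$ are Koszul}
\author{Claude}
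\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Gubeladze, a lattice polytope of dimension $n$ is normal once the lengths of its edges exceed a bound quadratic in $n$. We prove that if all edges are longer than $3n$, then the toric ring of the polytope is Koszul over every field. Linear growth in $n$ is best possible.
\end{abstract}

\maketitle

\section*{Introduction}

Let $P$ be a lattice polytope of dimension $n\geq 1$, let $(X,L)$ be the corresponding polarized toric variety over a field $k$, and let $R=\bigoplus_{j\geq 0}H^0(X,L^j)$. Suppose that $P$ is the $\ell$-th dilate of another lattice polytope. Then $R$ is generated in degree one if $\ell\geq n-1$ \cite{EW}, \cite{BGT}, it is Koszul if $\ell\geq n$ \cite{BGT}, and in characteristic zero $L$ has property $N_p$ if $\ell\geq n-1+p$ \cite{HSS}.

The \emph{long edge problem} asks what remains of these results if we only know that every edge of $P$ has lattice length at least $\ell$, that is, that $L\cdot C\geq \ell$ for every invariant curve $C$. Answering a question from \cite{HHM}, Gubeladze \cite{Gub} showed that $R$ is generated in degree one if $\ell\geq 4n(n+1)$, and Haase and Hofmann \cite{HH} lowered this to $2n(n+1)$. We have not found any corresponding result on equations or syzygies in the literature. Here we solve the problem for the Koszul property, with a bound of the optimal order.

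\begin{theorem}\label{thm-main}
Let $P$ be a lattice polytope of dimension $n$ whose edges have lattice length at least $\ell$, and let $k$ be any field.
\begin{enumerate}
\item If $\ell>3n$, then $R$ is a Koszul algebra. In particular, $P$ is normal and its toric ideal is generated by quadrics.
\item If $p\geq 1$ and $\ell>(2p+1)n$, then $L$ has property $N_p$.
\end{enumerate}
\end{theorem}

The proofs for dilates use an $\ell$-th root of $L$. Such a root need not exist, but fractional powers of $L$ become available after pulling back by the toric Frobenius morphisms $F_q$. We therefore measure a vector bundle $\Ee$ by the regularity of $F_q^*\Ee$ for large $q$. Our main technical result (Theorem \ref{thm-mult}) gives a condition under which the sections of $F_q^*\Ee\otimes L^j$ are generated by those of $\Ee$. To prove it, we split these sections according to their weights modulo $q$, and we shrink the polytope $jP$ in such a way that each moving face contains a suitable zonotope. This zonotope meets every residue class in its affine span (Lemma \ref{lem-cover}). Theorem \ref{thm-main} then follows by passing to kernel bundles.

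Several ingredients come from elsewhere. Fractional twists, defined through multiplication maps, were applied to syzygies of abelian varieties by Jiang and Pareschi \cite{JP} and Caucci \cite{Caucci}; see also \cite{LPP}. The regularity of Frobenius pull-backs was studied by Arapura \cite{Arapura}, and the reductions to kernel bundles go back to Kempf \cite{Kempf} and Pareschi \cite{Pareschi}. For $\Ee=L$, Theorem \ref{thm-mult} is a form of Gubeladze's convex normality.

We expect that the constant $3$ can be lowered. Our method reaches neither the value $n$ known for dilates nor an additive bound in (2); see Section \ref{sec-end}.

\section{Proof of a covering lemma}

A parallelepiped spanned by linearly independent lattice vectors covers the space by its lattice translates. We need the same property for Minkowski averages of such parallelepipeds. Given a finite family $(e_i)$ of vectors spanning a real vector space, we call $t=(t_i)$ a \emph{fractional basis} if it is a convex combination of indicator vectors of subfamilies which are bases.

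\begin{lemma}\label{lem-cover}
Let $\Lambda$ be a lattice of rank $d$, let $(e_i)$ be a finite family in $\Lambda$ spanning $\Lambda_\RR$, and let $t$ be a fractional basis. Then the zonotope $Z=\sum_i t_i[0,e_i]$ satisfies $Z+\Lambda=\Lambda_\RR$.
\end{lemma}

We use the following theorem of Hara and Yoshida \cite{HY}, in the form given in \cite[Theorem 3.4]{MTW}. Let $g\in\ZZ[x_1,\ldots,x_d]$ be nonzero with $g(0)=0$. Let $\lct(g)$ be the supremum of all $c$ for which $|g|^{-2c}$ is integrable near $0\in\CC^d$. For a prime $q$, let
\[ \fpt_q(g)=\lim_{h\to\infty}q^{-h}\max\{a : g^a\notin (x_1^{q^h},\ldots,x_d^{q^h})\subseteq\FF_q[x_1,\ldots,x_d]\}. \]
Then \emph{$\fpt_q(g)$ tends to $\lct(g)$ as $q\to\infty$.}

\begin{proof}[Proof of Lemma \ref{lem-cover}]
We may assume that $\Lambda=\ZZ^d$ with $d\geq 1$ and, by compactness, that $t_i=b_i/b$ with integers $b_i\geq 0$ and $b>0$. Let $\lambda_i$ be the linear form with coefficient vector $e_i$, and let $g=\prod\lambda_i^{b_i}$, a form of degree $bd$. If $t=\sum_B\mu_B 1_B$ is a convex combination of bases, then
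\[ |g|^{-2c}=\prod_B\Bigl(\prod_{i\in B}|\lambda_i|^{-2cb}\Bigr)^{\mu_B}. \]
Each inner product is locally integrable when $cb<1$, so H\"older's inequality gives $\lct(g)\geq 1/b$.

Fix $0<\delta<1$, let $q$ be a large prime, and put $a=\lfloor(1-\delta)q/b\rfloor$. If $g^a$ were in $(x_1^q,\ldots,x_d^q)$ modulo $q$, taking $q$-th powers repeatedly would give $\fpt_q(g)\leq a/q\leq(1-\delta)/b$. This is false for large $q$. Hence $g^a$ contains, modulo $q$, a monomial $x^\alpha$ with all $\alpha_j\leq q-1$.

Write $\chi^m$ for the element of a group algebra corresponding to $m$, and identify $\FF_q[\Lambda/q\Lambda]$ with $\FF_q[x_1,\ldots,x_d]/(x_1^q,\ldots,x_d^q)$ by $\chi^m=\prod_j(1+x_j)^{m_j}$. The linear part of $\chi^{e_i}-1$ is $\lambda_i$. Consider
\[ f=\prod_i(\chi^{e_i}-1)^{ab_i}\cdot\prod_j x_j^{q-1-\alpha_j}. \]
All its terms have degree at least $d(q-1)$ in the $x_j$, and the only such monomial surviving in the quotient is
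\[ \prod_j x_j^{q-1}=\sum_{m\in\Lambda/q\Lambda}\chi^m. \]
Its coefficient in $f$ is the coefficient of $x^\alpha$ in $g^a$, which is nonzero. So the Newton polytope of $f$, viewed now as a Laurent polynomial in $\chi$, meets every class of $\Lambda/q\Lambda$.

This polytope lies in $qZ+\prod_j[0,q-1-\alpha_j]$, and
\[ \sum_j(q-1-\alpha_j)=d(q-1-ab)\leq d(\delta q+b). \]
Thus every point of $\frac1q\Lambda$ is within distance $d(\delta+b/q)$ of $Z+\Lambda$. Letting $q\to\infty$ and then $\delta\to 0$, we find that the closed set $Z+\Lambda$ is dense.
\end{proof}

\begin{remark}
The auxiliary prime $q$ has nothing to do with the field $k$. Covering $\Lambda/q\Lambda$ by a polytope is also the condition in Payne's criterion for diagonal Frobenius splitting \cite{Payne}. We claim no priority for the lemma itself: for the edge vectors of a graph it gives bounds on circular colourings, and bounds of this kind were recently obtained by Naserasr \cite{Naserasr}.
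\end{remark}

\section{Proof of the multiplication theorem}

From now on $P$, $X$, $L$ and $\ell$ are as in Theorem \ref{thm-main}, with no lower bound imposed on $\ell$ yet. We may assume that $k$ is algebraically closed. Let $M$ be the character lattice. The bundle $L$ is ample and globally generated. For $j\geq 0$, the higher cohomology of $L^j$ vanishes and $H^0(X,L^j)$ has the basis $\chi^m$, $m\in jP\cap M$.

On any toric variety and for any integer $q\geq 1$ there is a finite surjective endomorphism $F_q$ with $F_q^*\chi^m=\chi^{qm}$. If $D$ is an invariant divisor, sorting monomials by their classes modulo $q$ gives
\begin{equation}\label{eq-dec}
F_{q*}\Oo(D)=\bigoplus_{\gamma\in M/qM}(F_{q*}\Oo(D))_\gamma,\qquad (F_{q*}\Oo(D))_0=\Oo(\lfloor D/q\rfloor).
\end{equation}
In the smooth case this is Thomsen's decomposition \cite{Thomsen}; see \cite{Fujino}, \cite{Achinger} for its use in computing cohomology. Applying it to a Cartier multiple of $D$, we obtain the standard vanishing
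\begin{equation}\label{eq-van}
H^i(Y,\Oo(\lfloor D\rfloor))=0\quad\text{for } i>0
\end{equation}
for every invariant ample $\QQ$-divisor $D$ on a projective toric variety $Y$.

For a vector bundle $\Ee$ on $X$, let $\rho(\Ee)$ be the infimum of the real numbers $\tau$ such that for all sufficiently large $q$,
\[ H^i(X,F_q^*\Ee\otimes L^j)=0\quad\text{whenever } i>0 \text{ and } j\geq \tau q. \]
Since $F_q^*L=L^q$, we have $\rho(\Ee\otimes L)=\rho(\Ee)-1$ and $\rho(L)\leq-1$.

\begin{theorem}\label{thm-mult}
Let $\Ee$ be a vector bundle on $X$ with $\rho(\Ee)<-n/\ell$. Then for all sufficiently large $q$ and all $j\geq 2nq/\ell$, the map
\[ H^0(X,\Ee)\otimes H^0(X,L^j)\longrightarrow H^0(X,F_q^*\Ee\otimes L^j) \]
given by pull-back and multiplication is surjective.
\end{theorem}

We begin with a resolution of $F_q^*\Ee$ by powers of $L$.

\begin{lemma}\label{lem-res}
Let $\Ee$ and $\Ee'$ be vector bundles on $X$ with finite $\rho$.
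\begin{enumerate}
\item Let $\tau>\rho(\Ee)$, let $q$ be sufficiently large, and put $b=-\lceil \tau q\rceil-n$. There is a locally split exact sequence
\[ \cdots\to\Gg_1\to\Gg_0\to F_q^*\Ee\to 0 \]
in which $\Gg_i$ is a finite direct sum of copies of $L^{b-in}$, and the last map is the evaluation map on $\Gg_0=H^0(X,F_q^*\Ee\otimes L^{-b})\otimes L^b$.
\item We have $\rho(\Ee\otimes\Ee')\leq\rho(\Ee)+\rho(\Ee')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\Ff$ be a vector bundle such that $\Ff\otimes L^j$ has no higher cohomology for $j\geq j_0$. Then $\Ff\otimes L^{j_0+n}$ is $0$-regular with respect to $L$. By Mumford's theorem \cite[Theorem 1.8.5]{Lazarsfeld}, which holds in any characteristic, it is globally generated and its sections generate those of all its twists by positive powers of $L$. So the kernel of
\[ H^0(X,\Ff\otimes L^{j_0+n})\otimes L^{-j_0-n}\to\Ff \]
is a vector bundle satisfying the same hypothesis as $\Ff$, with $j_0+n$ in place of $j_0$. Start from $\Ff=F_q^*\Ee$ and $j_0=\lceil \tau q\rceil$, and iterate.

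(2) Let $\tau'>\rho(\Ee')$, and tensor the sequence in (1) with $F_q^*\Ee'\otimes L^j$. If $q$ is large and $j\geq(\tau+\tau')q+n^2+1$, the terms with $i\leq n-1$ have no higher cohomology. Since $\dim X=n$, neither does $F_q^*(\Ee\otimes\Ee')\otimes L^j$.
\end{proof}

Next we describe how to shrink a multiple of $P$. Write the edges of $P$ as $e=[u_e,v_e]$, and call a set of edges \emph{independent} if their directions are linearly independent. For $0\leq i\leq n$, let
\[ B_i=\conv\Bigl\{\sum_{e\in S}(u_e+v_e) : S\text{ is an independent set of $i$ edges}\Bigr\}. \]
Given rational numbers $r>0$ and $j\geq 2rn$, put
\[ Q_i=(j-2ri)P+rB_i,\qquad Q_{i+\lambda}=(1-\lambda)Q_i+\lambda Q_{i+1}\quad(0\leq\lambda\leq 1). \]
As $B_{i+1}\subseteq B_i+2P$, the polytopes $Q_s$, $0\leq s\leq n$, decrease from $Q_0=jP$. For $\xi\in M^\vee$ and a polytope $Q$, we denote by $Q^\xi$ the face on which $\xi$ is minimal. We allow $\xi=0$.

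\begin{lemma}\label{lem-face}
Let $\xi\in M^\vee$, $G=P^\xi$ and $d=\dim G$.
\begin{enumerate}
\item The minimum of $\xi$ on $Q_s$ is constant for $0\leq s\leq d$.
\item If $s\geq d$, every point of $Q_s^\xi$ has the form
\[ y+r\sum_{e\subseteq G}t_e(u_e+v_e), \]
where $y\in(j-2rd)P$ and $t$ is a fractional basis of the family of edge directions of $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h=\min_P\xi$, and give the edge $e$ the weight $\xi(u_e+v_e)-2h$. Edges of $G$ have weight zero, and all other edges have positive weight. The minimum of $\xi$ on $Q_i$ is $jh+rw_i$, where $w_i$ is the least weight of an independent set of $i$ edges. The edge directions of $G$ span a space of dimension $d$, so $w_i=0$ for $i\leq d$. This proves (1).

Let $i\geq d$, and let $S$ be an independent set of $i$ edges of weight $w_i$. We claim that $S$ contains $d$ edges of $G$. If not, some edge $f$ of $G$ is independent of the edges of $S$ lying in $G$. If $S\cup\{f\}$ is independent, replace any edge of $S$ outside $G$ by $f$. Otherwise the unique circuit in $S\cup\{f\}$ contains an edge outside $G$, and we replace that edge by $f$. In both cases the weight drops, which proves the claim.

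It follows that for $s\geq d$ every point of $Q_s^\xi$ lies in $(j-2rs)P+r\sum_e t_e(u_e+v_e)$ for some $t\geq 0$ with $\sum_e t_e=s$ whose restriction to the edges of $G$ is a fractional basis. The edges outside $G$ contribute a point of $2r(s-d)P$, and (2) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-mult}]
Choose $\tau$ with $\rho(\Ee)<\tau<-n/\ell$, let $b$ be as in Lemma \ref{lem-res}, and put $r=q/\ell$. For large $q$ we have $b\geq rn$ and $b\geq n^2$. Fix such a $q$ and an integer $j\geq 2rn$, and let $W$ be the image of the map in the theorem.

\medskip
\emph{Step 1: elements of $W$.} By \eqref{eq-dec} and the projection formula, the space
\[ H^0(X,F_q^*\Ee\otimes L^{-b})=H^0(X,\Ee\otimes F_{q*}L^{-b}) \]
is graded by $M/qM$. Below, $\sigma$ denotes a homogeneous element of this space, and $-\gamma$ denotes its degree. We regard $\gamma$ as a coset in $M$. If $m\in bP\cap\gamma$, then $\sigma\chi^m$ is a section of $F_q^*\Ee$ of degree zero, so it is pulled back from $\Ee$. Therefore
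\begin{equation}\label{eq-W}
\sigma\chi^x\in W\quad\text{for all }x\in(bP\cap\gamma)+(jP\cap M).
\end{equation}

\medskip
\emph{Step 2: a filtration.} Let $\pi\colon Y\to X$ be a smooth projective toric modification whose fan refines the normal fans of $B_1,\ldots,B_n$. For a primitive ray generator $\xi$ of this fan, let $E_\xi$ be the corresponding prime divisor. Choose a polytope $A$ of an ample $\QQ$-divisor on $Y$, containing the origin and so small that $|\xi|<1$ on $A$ for all these $\xi$. In particular,
\begin{equation}\label{eq-A}
(jP+A)\cap M=jP\cap M.
\end{equation}
The polytope $Q_s+A$ defines an ample $\RR$-divisor
\[ D_s=\sum_\xi a_\xi(s)E_\xi,\qquad a_\xi(s)=-\min_{Q_s+A}\xi. \]
The functions $a_\xi$ are continuous, nonincreasing and piecewise linear with rational coefficients, and $\Oo(\lfloor D_0\rfloor)=\pi^*L^j$.

We pass from $\lfloor D_0\rfloor$ to $\lfloor D_n\rfloor$ one prime divisor at a time. To each pair $(\xi,a)$, where $a$ is an integer with $a_\xi(n)<a\leq a_\xi(0)$, assign as its \emph{time} the largest $s$ with $a_\xi(s)=a$. This time is rational, and by Lemma \ref{lem-face}(1) it is at least $\dim P^\xi$. Order the pairs by time, breaking ties arbitrarily, and subtract $E_\xi$ for each pair in turn.

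Let $D=\sum a'_\eta E_\eta$ be the divisor reached just before a pair $(\xi,a)$ of time $s$. Then $a'_\xi=a_\xi(s)$, and
\begin{equation}\label{eq-between}
a_\eta(s)-1\leq a'_\eta\leq a_\eta(s)\quad\text{for all }\eta.
\end{equation}
The final divisor $D=\lfloor D_n\rfloor$ also satisfies \eqref{eq-between}, with $s=n$. By \eqref{eq-between}, each of these divisors $D$ is the round-down of an arbitrarily small rational perturbation of $D_s$, and hence of an ample $\QQ$-divisor. So \eqref{eq-van} shows that $\pi^*L^c\otimes\Oo(D)$ has no higher cohomology for $c\geq 0$.

The spaces
\[ H(D)=H^0(Y,\pi^*F_q^*\Ee\otimes\Oo(D)) \]
form a decreasing filtration of $H^0(X,F_q^*\Ee\otimes L^j)$. Pull the resolution of Lemma \ref{lem-res} back to $Y$ and twist it by $\Oo(D)$. It remains exact, and its terms with $i\leq n$ have no higher cohomology because $b\geq n^2$. Its last map is therefore surjective on global sections. In other words, $H(D)$ is spanned by the products $\sigma\chi^x$ with
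\[ \chi^x\in H^0(Y,\pi^*L^b\otimes\Oo(D)). \]
By \eqref{eq-between}, these exponents satisfy $x\in bP+Q_s+A$.

\medskip
\emph{Step 3: the zonotope.} Let $\xi\in M^\vee$, $G=P^\xi$ and $s\geq d=\dim G$. We claim that
\begin{equation}\label{eq-claim}
x\in(bG+Q_s^\xi+A)\cap M\ \text{ and }\ \gamma\cap\aff(bG)\neq\emptyset\quad\Longrightarrow\quad\sigma\chi^x\in W.
\end{equation}
Since $b\geq rd$, Lemma \ref{lem-face}(2) allows us to write
\[ x=g'+g''+y+r\sum_{e\subseteq G}t_e(u_e+v_e)+z, \]
with $g'\in(b-rd)G$, $g''\in rdG$, $y\in(j-2rd)P$, $z\in A$, and $t$ a fractional basis. As $\sum t_e=d$, the zonotope
\[ Z=g'+r\sum_{e\subseteq G}t_e[u_e,v_e] \]
lies in $bG$.

Let $M_G$ be the lattice of vectors in $M$ parallel to $G$. Each segment $r[u_e,v_e]$ has lattice length at least $r\ell=q$, so it contains a translate of a segment joining $0$ to a nonzero vector of $qM_G$. The set $\gamma\cap\aff(bG)$ is a coset of $qM_G$. By Lemma \ref{lem-cover}, applied to the lattice $qM_G$, it contains a point of $Z$, say
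\[ m=g'+r\sum_e t_ew_e,\qquad w_e\in[u_e,v_e]. \]
Since $u_e+v_e-w_e\in P$, we get
\[ x-m=g''+y+r\sum_e t_e(u_e+v_e-w_e)+z\ \in\ jP+A. \]
Now \eqref{eq-A} and \eqref{eq-W} give \eqref{eq-claim}.

\medskip
\emph{Step 4: conclusion.} Taking $\xi=0$ and $s=n$ in \eqref{eq-claim}, we see that $H(\lfloor D_n\rfloor)\subseteq W$. It remains to prove that
\[ H(D)\subseteq W+H(D-E_\xi) \]
at each step of the filtration. Let $s$ be the time of the step, let $G=P^\xi$, and let $\sigma\chi^x$ be one of the spanning elements of $H(D)$.

If the section $\chi^x$ of $\pi^*L^b\otimes\Oo(D)$ vanishes on $E_\xi$, then $\sigma\chi^x\in H(D-E_\xi)$. Otherwise, since $a'_\xi=a_\xi(s)$, the point $x$ lies on the face
\[ (bP+Q_s+A)^\xi\subseteq bG+Q_s^\xi+A. \]
If moreover $\gamma$ meets $\aff(bG)$, then $\sigma\chi^x\in W$ by \eqref{eq-claim}.

Suppose finally that $\gamma$ does not meet $\aff(bG)$. Let $v$ be a vertex of $G$ and $U\subseteq X$ the corresponding affine chart, on which $\chi^{bv}$ trivializes $L^b$. The section $\sigma\chi^{bv}$ of $F_q^*\Ee$ over $U$ has degree $bv-\gamma$. It is thus a sum of terms $\chi^wF_q^*\nu$, where $\nu\in\Ee(U)$, $\chi^w\in\Oo(U)$ and $bv-w\in\gamma$. None of these $w$ lies in $M_G$, so every $\chi^w$ vanishes on the orbit closure corresponding to $G$. That orbit closure is $\pi(E_\xi)$. Hence $\pi^*\sigma$ vanishes on $E_\xi$, and again $\sigma\chi^x\in H(D-E_\xi)$.
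\end{proof}

The point of the following consequence is that the bound for the kernel does not depend on $\Ee$.

\begin{corollary*}
If $\rho(\Ee)<-n/\ell$, then $\Ee$ is globally generated, and the kernel $K_\Ee$ of $H^0(X,\Ee)\otimes\Oo_X\to\Ee$ satisfies $\rho(K_\Ee)\leq 2n/\ell$. Moreover,
\[ H^0(X,\Ee)\otimes H^0(X,L^j)\to H^0(X,\Ee\otimes L^j) \]
is surjective for every integer $j\geq 2n/\ell$.
\end{corollary*}

\begin{proof}
Let $q$ be large. The bundle $F_q^*\Ee\otimes L^j$ is globally generated for $j\gg 0$, so by Theorem \ref{thm-mult} the sections of $\Ee$ generate $F_q^*\Ee$. As $F_q$ is surjective, they generate $\Ee$. For $j\geq 2nq/\ell$, consider the exact sequence
\[ 0\to F_q^*K_\Ee\otimes L^j\to H^0(X,\Ee)\otimes L^j\to F_q^*\Ee\otimes L^j\to 0. \]
It is exact on global sections by Theorem \ref{thm-mult}, and its last two terms have no higher cohomology. Hence the first term has none either, which gives the bound on $\rho(K_\Ee)$. Finally, for $j\geq 2n/\ell$, the decomposition \eqref{eq-dec} exhibits $H^1(X,K_\Ee\otimes L^j)$ as a direct summand of $H^1(X,F_q^*K_\Ee\otimes L^{qj})=0$.
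\end{proof}

\section{Proof of Theorem \ref{thm-main}}

Recall that $R$ is \emph{Koszul} if $k$ has a linear free resolution over $R$. Put $V=H^0(X,L)$. The bundle $L$ has \emph{property $N_p$} if $\Tor_i^{\Sym V}(R,k)_c=0$ for $0\leq i\leq p$ and $c\geq i+2$.

\begin{proof}[Proof of (1)]
Assume that $\ell>3n$. Put $\Ee_0=L$ and $\Ee_{h+1}=K_{\Ee_h}\otimes L$. By the Corollary and induction on $h$, all these bundles are defined and satisfy
\[ \rho(\Ee_h)\leq\frac{2n}{\ell}-1<-\frac{n}{\ell}. \]
Since $2n/\ell<1$, the Corollary also shows that the $R$-modules
\[ \Gamma_h=\bigoplus_{j\geq 0}H^0(X,\Ee_h\otimes L^j) \]
are generated in degree zero. As $H^0(X,K_{\Ee_h})=0$, we obtain exact sequences
\[ 0\to\Gamma_{h+1}(-1)\to H^0(X,\Ee_h)\otimes R\to\Gamma_h\to 0. \]
Splicing them with $0\to\Gamma_0(-1)\to R\to k\to 0$ gives a linear free resolution of $k$.
\end{proof}

\begin{proof}[Proof of (2)]
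Assume that $p\geq 1$ and $\ell>(2p+1)n$. For $0\leq h\leq p$ and $j\geq 1$, Lemma \ref{lem-res}(2) and the Corollary give
\[ \rho(K_L^{\otimes h}\otimes L^j)\leq\frac{2pn}{\ell}-1<-\frac n\ell. \]
Let $N_h=\bigoplus_{j\geq 1}H^0(X,K_L^{\otimes h}\otimes L^j)$, and let $N'_h\subseteq N_h$ be its part in degrees at least two. By the Corollary, for $h\leq p$ multiplication gives an exact sequence of $\Sym V$-modules
\[ 0\to N_{h+1}(-1)\to V\otimes N_h(-1)\to N'_h\to 0. \]

We conclude by Kempf's argument \cite{Kempf}, which is valid in every characteristic. All Tor groups are taken over $\Sym V$. We show by induction on $i$ that $\Tor_i(N_h,k)_c=0$ for $i+h\leq p$ and $c\geq i+2$. Consider the maps
\[ V\otimes\Tor_i(N_h,k)_{c-1}\to\Tor_i(N'_h,k)_c\to\Tor_i(N_h,k)_c. \]
The first is surjective, since $\Tor_{i-1}(N_{h+1},k)_{c-1}=0$ by induction (or trivially, if $i=0$). The second is surjective, since $N_h/N'_h$ is a sum of copies of $k(-1)$. The composite is multiplication by $V$ on a Tor group with coefficients in $k$, so it is zero. This proves the assertion. The case $h=0$ and the sequence $0\to N_0\to R\to k\to 0$ give property $N_p$.
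\end{proof}

\section{End remarks}\label{sec-end}

Let $\ell(n)$ be the least integer such that every lattice $n$-polytope with edges of length at least $\ell(n)$ has a Koszul ring $R$. Theorem \ref{thm-main} determines its order of growth.

\begin{obs}
For $n\geq 3$ we have $n-1\leq\ell(n)\leq 3n+1$.
\end{obs}

The lower bound comes from a classical example (compare \cite{EW}). Let $\Delta$ be the simplex with vertices $0$, the first $n-1$ unit vectors, and $(1,\ldots,1,n-1)$. A lattice point of $\RR_{\geq0}\Delta$ with last coordinate $1$ has all its coordinates positive, so it lies in $c\Delta$ only if $c\geq n-2+\frac1{n-1}$. The point $(1,\ldots,1)$ attains this bound. It therefore lies in $2(n-2)\Delta$, but is not a sum of two lattice points of $(n-2)\Delta$.

For smooth polytopes, the conjectures of Oda and B\o gvad predict normality and quadratic generation with no condition on the edges; see \cite{CP} for recent progress. Our proof makes no use of smoothness and does not settle these conjectures. We also do not know whether $\ell(n)\leq n$, as for dilates, or whether the bound in Theorem \ref{thm-main}(2) can be replaced by a constant multiple of $n+p$.

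\end{document}
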